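# Zdunik's dichotomy for stationary random rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mayer, Skorulski and Urbański proved that the Julia set of an independent, uniformly expanding random perturbation of $z^d$ almost surely has dimension greater than one. We remove independence, expansion and the special form of the maps. For every stationary ergodic sequence of rational maps with a logarithmic moment, the Julia set has strictly larger dimension than the equilibrium measure, unless the sequence is of power, Chebyshev or Lattès type. In particular, a connected random polynomial Julia set is almost surely a circle, a segment, or of dimension greater than one.

## 1. Introduction

Let $(f_n)_{n\in\mathbb Z}$ be a stationary ergodic sequence of nonconstant rational maps. Put
$$d_n=\deg f_n,\qquad f_{a,b}=f_{b-1}\circ\dots\circ f_a,\qquad D_{a,b}=\deg f_{a,b}.$$
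Derivatives are measured in the spherical metric unless stated otherwise, $\sigma$ is normalized spherical area, and $L_n=\max|f_n'|$. Our only hypothesis is
$$\mathbb E\log L_0<\infty,\qquad \mathbb P(d_0\ge2)>0.\tag{H}$$
Since $d_0=\int|f_0'|^2d\sigma\le L_0^2$, the number $h=\mathbb E\log d_0$ is positive and finite.

The *equilibrium measures* $\mu_n=\lim_{b\to\infty}f_{n,b}^*\sigma/D_{n,b}$ exist almost surely (Lemma 1). The *Julia set* is $J_n=\operatorname{supp}\mu_n$. It is always contained in the set where $(f_{n,b})_b$ fails to be normal, and the two coincide for compact families of degree $d\ge2$ [Jo]. For polynomials it is the boundary of the escaping set. Put
$$\chi=\mathbb E\int\log|f_0'|\,d\mu_0 .$$
Throughout, $\dim$ is Hausdorff dimension.

### Previous results

For a single rational map, Zdunik [Zd] proved that $\dim J>\dim\mu$ except for power, Chebyshev and Lattès maps. Consequently a connected polynomial Julia set is a circle, a segment, or has dimension greater than one. For later work on connected Julia sets see [PZ] and the preprint [DD]; the text of the latter was not available to me.

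For random maps, the strongest result of this kind that I know is due to Mayer, Skorulski and Urbański. It is the principal application of their division of conformal systems into essentially random and quasi-deterministic ones, and it answers a question of Brück and Büger [Br, BB]. Put $\delta_d=(d-1)d^{-d/(d-1)}$, so that $\delta_2=1/4$.

> **Theorem** [MSU, §8.3]. Let $f_n=z^d+c_n$, where the $c_n$ are independent, identically distributed, not almost surely zero, and $|c_n|\le\delta<\delta_d$. Then $1<\dim J_0<2$ almost surely.

Their general criteria for $\dim J_0>1$ assume uniform expansion. They also assume either unbounded oscillation of the Birkhoff sums of the pressure, or independent or Gibbs noise together with one fibre already known to have dimension greater than one.

Sumi [Su] proved porosity of semi-hyperbolic fibre Julia sets, and positivity of the dimension without hyperbolicity. Lech and Zdunik [LZ] computed $\dim\mu_0$ for bounded independent quadratic sequences whose critical point typically escapes fast. These results do not give a strict inequality between $\dim J_0$ and $\dim\mu_0$.

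### New results

Call a realization *exceptional* if one of the following holds, with $n$ ranging over $n\ge0$.

* **(P)** There are Möbius maps $M_n$ with $M_{n+1}\circ f_n\circ M_n^{-1}=z^{d_n}$, and $M_n$ sends $\mu_n$ to normalized length on the unit circle.
* **(C)** There are Möbius maps $M_n$ with $M_{n+1}\circ f_n\circ M_n^{-1}=T_{d_n}$, where $T_d(\cos u)=\cos du$, and $M_n$ sends $\mu_n$ to the arcsine law on $[-1,1]$.
* **(L)** There are complex tori $E_n$, branched Galois coverings $\pi_n:E_n\to\hat{\mathbb C}$ and holomorphic maps $A_n:E_n\to E_{n+1}$ with $f_n\circ\pi_n=\pi_{n+1}\circ A_n$, and $\pi_n$ sends Haar measure to $\mu_n$.

**Theorem A.** *Assume* (H). *Then $h/2\le\chi<\infty$, and $\mu_0$ is almost surely exact dimensional, of dimension $\alpha=h/\chi$. Exactly one of the following holds.*

1. *There is a constant $\alpha'>\alpha$ such that $\dim J_0\ge\alpha'$ almost surely.*
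2. *The sequence is almost surely exceptional. In this case $\dim J_0=\alpha\in\{1,2\}$.*

The dimension formula is of a familiar type. The new assertion is the dichotomy. It needs no mixing of the noise and no hyperbolicity. Critical points may lie in the Julia sets, and degrees and coefficients may be unbounded. Constant sequences give back Zdunik's theorem, which we do not use.

**Theorem B.** *Assume* (H) *and that the $f_n$ are polynomials. Then $\mu_0$ is harmonic measure from infinity, and $\dim\mu_0<\dim J_0$ almost surely unless* (P) *or* (C) *holds almost surely with affine $M_n$. Almost surely, if $J_0$ is connected, then it is a circle, a straight segment, or has dimension greater than one.*

**Theorem C.** *Let $f_n=z^d+c_n$, with $d\ge2$ and $(c_n)$ stationary and ergodic.*

(a) *If $|c_n|\le\delta_d$ and $c_0$ is not almost surely zero, then $1<\dim J_0<2$ almost surely.*

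(b) *If $d=2$ and $\mathbb E\log^+|c_0|<\infty$, then $\dim\mu_0=\dim J_0$ almost surely if and only if $c_{n+1}=-c_n^2/2$ almost surely. For independent $c_n$ this means $c_n\equiv0$ or $c_n\equiv-2$.*

Part (a) extends the theorem of [MSU] to all ergodic noise and to the endpoint $\delta_d$, where uniform expansion can fail. Part (b) yields exceptions that are truly random: take $c_n=-2\zeta_n$, with $\zeta_n$ uniform on the unit circle and $\zeta_{n+1}=\zeta_n^2$. Stationarity cannot be dropped: for $d=2$ the sequence $(\frac15,0,0,\dots)$ gives a smooth Cassini oval.

### Method and credits

As in [Zd], we build a Cantor subset of $J_0$ from inverse branches with unusually large derivative. Zdunik obtains them from a central limit theorem, and [MSU] relies on a law of the iterated logarithm. We replace these limit theorems by a counting argument. We find two interchangeable branches with different derivatives, and exchange one for the other at a small positive proportion of times. This is in the spirit of the local modifications of Lanford and Ruelle [LR].

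Several tools are adapted from deterministic dynamics:

* the count of inverse branches from [Ly, BD];
* affine coordinates along backward orbits, as in [LM];
* Sullivan's distinction between linear and nonlinear repellers (see [PU], and [JX] for its use in recognizing exceptional maps);
* the nice sets of [RL], constructed as in [Do].

For compact families, the measures $\mu_n$ and the bound $\chi\ge h/2$ are in [Jo].

## 2. Measures and backward orbits

Write $f_n(\omega)=f_0(\theta^n\omega)$, where $\theta$ is an ergodic automorphism of a standard probability space $(\Omega,\mathbb P)$. After taking the product with a Bernoulli shift we may assume:

**(R)** For every $N$, each set of positive measure has a subset of positive measure whose return times are all at least $N$.

Indeed, cylinders with return times at least $N$ cover almost all of the Bernoulli factor. We often use two consequences of Birkhoff's theorem. Integrable functions are $o(n)$ along almost every orbit, and the visit times $n_j$ to a set of positive measure satisfy $n_{j+1}/n_j\to1$.

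Distances are chordal: $[z,w]=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}$. A *disc* is a ball $B(p,R)$ with $R\le1/2$, and a *rational disc* is a member of a fixed countable base of discs. A *branch* of $f_{a,b}$ on a disc is a holomorphic map $g$ with $f_{a,b}\circ g=\mathrm{id}$. Distinct branches on a disc have disjoint images.

Koebe's theorem gives an absolute constant $C_0$ with the following property. If $g$ is univalent on a disc $B(p,R)$ and its image has diameter at most $1/2$, then for $z,w\in B(p,R/2)$ and $t\le R/2$,
$$\begin{gathered}\big|\log|g'(z)|-\log|g'(w)|\big|\le C_0[z,w]/R,\\ B\big(g(p),t|g'(p)|/C_0\big)\subset g(B(p,t))\subset B\big(g(p),C_0t|g'(p)|\big).\end{gathered}\tag{1}$$

For a probability measure $\nu$ put $\mathcal P_\nu(z)=\int\log[z,w]\,d\nu(w)\le0$. We normalize $dd^c$ so that $dd^c\mathcal P_\nu=\nu-\sigma$.

**Lemma 1.** *Almost surely the measures $\mu_n$ exist, have bounded potentials, and satisfy $f_n^*\mu_{n+1}=d_n\mu_n$.*

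*Proof.* The measure $f_n^*\sigma/d_n$ is smooth and at most $L_n^2\sigma$, and balls of radius $t$ have area $t^2$. So its potential $u_n$ satisfies
$$0\le -u_n\le\int_0^1\min(1,L_n^2t^2)\frac{dt}t=\frac12+\log L_n.\tag{2}$$
We have
$$\frac{f_{a,b}^*\sigma}{D_{a,b}}=\sigma+dd^c\sum_{k=a}^{b-1}\frac{u_k\circ f_{a,k}}{D_{a,k}}.$$
The series converges uniformly, because $D_{a,k}$ grows exponentially and $\log L_k=o(k)$. The pullback relation passes to the limit. ∎

In particular, $\mu_n$ has no atoms, $(f_n)_*\mu_n=\mu_{n+1}$ and $f_n^{-1}(J_{n+1})=J_n$. The map $f_n$ sends $\mu_n$-null sets to $\mu_{n+1}$-null sets. A branch $g$ of $f_{a,b}$ satisfies $\mu_a(g(E))=\mu_b(E)/D_{a,b}$.

Let $X$ be the space of *orbits* $x=(\omega,(z_n)_{n\in\mathbb Z})$ with $f_n(z_n)=z_{n+1}$, and let $S$ be the shift on $X$. Let $Q_{\omega,z}$ be the law of the *past* $(z_{-n})_{n\ge1}$ obtained from $z_0=z$ by choosing successive preimages uniformly, with multiplicity. By Lemma 1 the measure
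$$m=\iint Q_{\omega,z}\,d\mu_0(z)\,d\mathbb P(\omega)$$
is $S$-invariant. "Almost every $(\omega,z)$" refers to $d\mu_0\,d\mathbb P$.

**Lemma 2.** *For almost every $(\omega,z)$, every Borel set $E$ of pasts and every continuous $\varphi$,*
$$\int_E\varphi(z_{-n})\,dQ_{\omega,z}-Q_{\omega,z}(E)\,\mu_{-n}(\varphi)\longrightarrow0.\tag{3}$$
*The measure $m$ is ergodic.*

*Proof.* The law of $z_{-n}$ differs from $\mu_{-n}$ by
$$D_{-n,0}^{-1}\,dd^c\big((\log[\cdot,z]-\mathcal P_{\mu_0})\circ f_{-n,0}\big).$$
Let $\varphi$ be smooth and let $E$ consist of all pasts. By Fubini's theorem, the modulus of the left side of (3) has $\mu_0$-integral in $z$ at most $C_\varphi\|\mathcal P_{\mu_0}\|_\infty/D_{-n,0}$. This is summable, so (3) holds for almost every $z$. A countable dense set of test functions gives it for all continuous $\varphi$ at once.

Applying this at all iterated preimages of $z$ gives (3) for cylinders $E$. Approximation gives it for Borel sets.

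Let $F(x)=b(\omega)\varphi(z_0)$ with $b$ bounded, and let $F^*$ be the limit of its backward Birkhoff averages. By (3) and ergodicity of $\theta$, we have $\int_EF^*dQ_{\omega,z}=Q_{\omega,z}(E)\int F\,dm$ for all $E$. So $F^*$ is constant. Such functions $F$ and their shifts span a dense subspace of $L^1(m)$, which proves ergodicity. ∎

Put $\gamma=h/4$. For a disc $O$, let $H_\omega(O)$ be the set of sequences $g=(g_n)_{n\ge1}$, where $g_n$ is a branch of $f_{-n,0}$ on $O$ and
$$f_{-n-1}\circ g_{n+1}=g_n,\qquad \operatorname{diam}g_n(O)\le\tfrac12e^{-\gamma n}.$$
An orbit *extends to $O$* if $z_0\in O$ and its past is $(g_n(z_0))$ for some $g\in H_\omega(O)$.

For $z\in O$, evaluation at $z$ embeds $H_\omega(O)$ in the set of pasts of $z$. The restriction of $Q_{\omega,z}$ is a measure $Q^O_\omega$ on $H_\omega(O)$ that **does not depend on $z$**. Indeed, $H_\omega(O)$ is the set of infinite paths in a tree of branches, and each branch of level $n$ has probability $1/D_{-n,0}$ for every $z$. So, on orbits extending to $O$,
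$$dm=dQ^O_\omega(g)\,d\mu_0(z_0)\,d\mathbb P(\omega).\tag{4}$$

**Lemma 3.** *Almost every orbit extends to a disc centred at $z_0$. The function $\log|f_0'(z_0)|$ is $m$-integrable, $\chi\ge h/2$, and $\mu_0$ is almost surely exact dimensional of dimension $h/\chi$.*

*Proof.* Fix a typical $\omega$ and a point $z$ that is not a critical value of any $f_{-n,0}$. This excludes only countably many points. Let $E_n$ be the set of pasts for which there is a branch $g_n$ on $B(z,r)$ with $g_n(z)=z_{-n}$.

On $E_n\setminus E_{n+1}$, the simply connected set $g_n(B(z,r))$ contains a critical value of $f_{-n-1}$. Distinct branches have disjoint images, so
$$Q_{\omega,z}(E_n\setminus E_{n+1})\le2d_{-n-1}/D_{-n,0}.$$
The right side is summable. For fixed $n$ the left side vanishes when $r$ is small. Hence $Q_{\omega,z}(\bigcap E_n)\to1$ as $r\to0$.

Disjointness also gives $\int_{E_n}\sigma(g_n(B(z,r)))\,dQ_{\omega,z}\le1/D_{-n,0}$. By Borel–Cantelli, almost surely on $\bigcap E_n$ this area is eventually at most $n^2/D_{-n,0}$. By the length–area inequality, the image of some circle $\partial B(z,t)$ with $r/2<t<r$ then has length $O(nD_{-n,0}^{-1/2})$. The image of $B(z,t)$ has small area, so it is the small side of this curve. Thus
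$$\operatorname{diam}g_n(B(z,r/2))=O(nD_{-n,0}^{-1/2}).$$
Shrinking the disc to handle finitely many $n$ proves the first claim.

Cauchy's estimate gives the same bound for $|g_n'(z)|$. Since $\log|f_0'|\le\log L_0$, Birkhoff's theorem applies and gives $h/2\le\chi<\infty$, and hence integrability.

Choose $\rho,c>0$ such that the orbits extending to $B(z_0,\rho)$ and having $\mu_0(B(z_0,\rho/2))\ge c$ form a set of positive measure. Let $n_j$ be the forward visit times of a typical orbit to this set. The pullback of $B(z_{n_j},\rho/2)$ along the orbit to time $0$ has measure $e^{-hn_j+o(n_j)}$. By (1) it lies between two balls about $z_0$ of radii $e^{-\chi n_j+o(n_j)}$. As $n_{j+1}/n_j\to1$, the local dimension at $z_0$ is $h/\chi$. ∎

**Lemma 4.** *Fix a disc $O$, a continuous $\varphi\ge0$, a neighbourhood $W$ of $\operatorname{supp}\varphi$, and $c>0$. For almost every $\omega$ with $\mu_0(O)>0$ and every $E\subset H_\omega(O)$ of positive measure, the following holds. For all large $n$ with $\mu_{-n}(\varphi)\ge c$, some $g\in E$ has $g_n(O)\subset W$.*

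*Proof.* Apply (3) at a typical $z\in O$, and use $\operatorname{diam}g_n(O)\le e^{-\gamma n}$. ∎

## 3. Linearizers and the linear case

Choose rotations $\xi_z$ of the sphere, Borel in $z$, with $\xi_z(z)=0$. Let $\lambda(x)$ be the complex derivative of $\xi_{z_1}\circ f_0\circ\xi_{z_0}^{-1}$ at $0$, so that $|\lambda(x)|=|f_0'(z_0)|$. Put $\lambda_n(x)=\lambda(S^{-1}x)\cdots\lambda(S^{-n}x)$.

**Lemma 5.** *For almost every $x$ the following holds. If $x$ extends to $O$, with branches $g_n$, then*
$$\Phi_x=\lim_n\lambda_n(x)\,\xi_{z_{-n}}\circ g_n\tag{5}$$
*exists uniformly on $O$ and is univalent. Its inverse extends to a meromorphic function $\Psi_x$ on $\mathbb C$, measurable in $x$, with*
$$\Psi_x(0)=z_0,\qquad f_0(\Psi_x(u))=\Psi_{Sx}(\lambda(x)u).\tag{6}$$

*Proof.* A rational map $F$ with $F(0)=0$ and spherical derivative at most $L$ satisfies $|F|\le1$ on $|u|\le1/(2L)$. Hence $|F(u)-F'(0)u|\le8L^2|u|^2$ for $|u|\le1/(4L)$.

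Put $v_n=\xi_{z_{-n}}\circ g_n$, so that $|v_n|\le e^{-\gamma n}$. For large $n$ we get
$$\frac{\lambda_{n-1}v_{n-1}}{\lambda_nv_n}=1+O\!\left(\frac{L_{-n}^2e^{-\gamma n}}{|\lambda(S^{-n}x)|}\right)=1+O(e^{-\gamma n/2}).$$
So (5) converges. The function $\Phi_x\circ\xi_{z_0}^{-1}$ has value $0$ and derivative $1$ at $0$, so $\Phi_x$ is univalent by Hurwitz's theorem. The identity $\Phi_{Sx}\circ f_0=\lambda(x)\Phi_x$ near $z_0$ is immediate from (5).

For some $\rho>0$ and infinitely many $n$, the orbit $S^{-n}x$ extends to $B(z_{-n},\rho)$. For these $n$, Koebe's theorem shows that $\Psi_{S^{-n}x}$ is defined on $|u|<\rho/4$. Since $|\lambda_n|\to\infty$, the identity
$$\Psi_x(u)=f_{-n,0}\big(\Psi_{S^{-n}x}(u/\lambda_n(x))\big)\tag{7}$$
extends $\Psi_x$ to $\mathbb C$. ∎

We record two consequences. First, measuring $|\Phi_x'|$ from the spherical to the Euclidean metric,
$$\frac{|g_n'(w_1)|}{|g_n'(w_2)|}\longrightarrow\frac{|\Phi_x'(w_1)|}{|\Phi_x'(w_2)|}\quad\text{locally uniformly on }O\times O.\tag{8}$$

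Second, let $x^w$ be the orbit through $w\in O$ with past $(g_n(w))$. If Lemma 5 holds for both $x$ and $x^w$, then
$$\Psi_{x^w}(v)=\Psi_x(\Phi_x(w)+cv)\quad\text{for some }c\ne0.\tag{9}$$
Indeed, $\xi_{g_n(w)}\circ g_n$ is a unimodular multiple of $(v_n-v_n(w))/(1+\overline{v_n(w)}v_n)$, and the denominator tends to $1$. So $\Phi_{x^w}$ is a multiple of $\Phi_x-\Phi_x(w)$.

Call the system **linear** if $\Psi_x$ almost surely depends only on $(\omega,z_0)$. In that case write $\Psi_x=\Psi_{\omega,z_0}$.

**Proposition 6.** *A linear system is almost surely exceptional.*

*Proof.* **Step 1.** We claim that for almost every $x$, for $\mu_0$-almost every $w$, and for *every* $u\in\Psi_x^{-1}(w)$,
$$\Psi_{\omega,w}(v)=\Psi_x(u+cv)\quad\text{for some }c\neq0.\tag{10}$$

Let $O$ be the first rational disc to which $x$ extends. By (4) and Fubini's theorem, for almost every $x$ and almost every $w\in O$, the orbit $x^w$ satisfies Lemma 5 and $\Psi_{x^w}=\Psi_{\omega,w}$. So (9) proves the claim for $|u|<t(x)$, where $t(x)>0$ is the distance from $0$ to the complement of $\Phi_x(O)$.

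For general $u$, recurrence gives $n$ with $|u/\lambda_n(x)|<t(S^{-n}x)$. By (7), the point $w'=\Psi_{S^{-n}x}(u/\lambda_n(x))$ is a preimage of $w$ under $f_{-n,0}$. The maps $f_{-n,0}$ send null sets to null sets. So, for almost every $w$, the case already proved applies at all such $w'$, and by (6) the function $f_{-n,0}\circ\Psi_{\theta^{-n}\omega,w'}$ is a linear reparametrization of $\Psi_{\omega,w}$. Composing (10) at time $-n$ with $f_{-n,0}$ proves the claim.

**Step 2.** Let $\Gamma_x$ be the group of affine maps $A$ with $\Psi_x\circ A=\Psi_x$. Its orbits lie in the fibres of $\Psi_x$, which are closed and discrete. So it is a discrete group of Euclidean isometries, and $\mathbb C/\Gamma_x$ is a compact Riemann surface with at most two punctures.

By (10), $\Gamma_x$ is transitive on almost every fibre. Since $\mu_0$ has no atoms, the induced map $\mathbb C/\Gamma_x\to\hat{\mathbb C}$ takes infinitely many values at most once. By Picard's theorem it has no essential singularity, and its extension to the compact surface then has degree one. Thus **the fibres of $\Psi_x$ are exactly the $\Gamma_x$-orbits**.

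**Step 3.** Put $\Psi_n=f_{0,n}\circ\Psi_x$, a linear reparametrization of $\Psi_{S^nx}$. Let $\Gamma_n$ be its group, $\Lambda_n$ the translation subgroup, and $k_n=[\Gamma_n:\Lambda_n]<\infty$. These objects depend measurably on $x$: the relation $\Psi\circ A=\Psi$ is closed and has countable sections, so the Lusin–Novikov theorem enumerates the groups measurably.

Counting orbits in a generic fibre shows that $\Gamma_n$ has index $d_n$ in $\Gamma_{n+1}$. So the rank of $\Lambda_n$ is independent of $n$. The sequence $k_n$ is stationary and nondecreasing, hence constant. Therefore $[\Lambda_{n+1}:\Lambda_n]=d_n$. Since $D_{0,n}\to\infty$, the rank is not zero.

In rank two, take $E_n=\mathbb C/\Lambda_n$, let $\pi_n$ be induced by $\Psi_n$, and let $A_n$ be induced by the identity. This gives the maps in (L).

In rank one, rescale $u$ so that $\Lambda_n=(2\pi/D_{0,n})\mathbb Z$. If $k_n=1$, Step 2 gives $\Psi_n(u)=M_n^{-1}(e^{iD_{0,n}u})$ with $M_n$ Möbius. Otherwise $k_n=2$, and moving the origin to the centre of a half-turn in $\Gamma_0$ gives $\Psi_n(u)=M_n^{-1}(\cos D_{0,n}u)$. These are the conjugacies in (P) and (C).

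It remains to identify the measures. Let $\nu_n$ be the model measure transported by $\pi_n$ or $M_n^{-1}$. It is the normalized image under $\Psi_n$ of Lebesgue measure, modulo $\Lambda_n$, on one of the following sets: the plane in case (L), the line through $0$ parallel to $\Lambda_n$ in case (P), or the line through the centres of half-turns in case (C). So $\nu_n$ is a fixed measurable function of $S^nx$.

Each $\nu_n$ has bounded potential, and $f_n^*\nu_{n+1}=d_n\nu_n$. Therefore
$$\nu_0-\frac{f_{0,n}^*\sigma}{D_{0,n}}=\frac{dd^c(\mathcal P_{\nu_n}\circ f_{0,n})}{D_{0,n}}.$$
By recurrence, $\|\mathcal P_{\nu_n}\|_\infty$ is bounded along a subsequence. Hence $\nu_0=\mu_0$, and pushing forward gives $\nu_n=\mu_n$. ∎

## 4. Two interchangeable branches

In Sections 4–6 we assume that the system is **not linear**.

**Lemma 7.** *There are discs $O_1,O_2\Subset O$, numbers $\tau\in\mathbb R$ and $\kappa>0$, and an event $\Omega_1$ of positive probability with the following properties. For $\omega\in\Omega_1$ we have $\mu_0(O_1),\mu_0(O_2)>0$. Moreover, there are sets $E_\omega^\pm\subset H_\omega(O)$ of positive measure and an integer $n(\omega)$ such that*
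$$\pm\left(\log\frac{|g_n'(w_1)|}{|g_n'(w_2)|}-\tau\right)>2\kappa\qquad(g\in E_\omega^\pm,\ w_i\in O_i,\ n\ge n(\omega)).\tag{11}$$

*Proof.* Consider pairs of orbits $x,y$ with the same $(\omega,z_0)$ and conditionally independent pasts. Nonlinearity says that $\Phi_x\ne\Phi_y$ with positive probability. The function $F=\Phi_x'/\Phi_y'$ is holomorphic near $z_0$, equals $1$ at $z_0$, and is nonconstant when $\Phi_x\ne\Phi_y$.

We claim that, with positive probability, there are points of $J_0$ arbitrarily near $z_0$ at which $|F|\ne1$. Suppose not. Then with positive probability $J_0$ lies, near $z_0$, in the level set $\{|F|=1\}$ of a nonconstant holomorphic function.

Such a level set is a regular analytic curve except at isolated points. So the points of $J_0$ near which $J_0$ lies in such a level set, but not in a regular analytic arc, form a discrete set. This set is countable and hence null. It follows that for some $K$ the following event in $X$ has positive measure: there is a real line $I$ through $0$ with
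$$\operatorname{dist}(v,I)\le K|v|^2\qquad\text{for all }v\in\xi_{z_0}(J_0),\ |v|<1/K.$$

For almost every $x$, infinitely many $S^{-n}x$ belong to this event, with lines $I_n$ say. Use the notation of Lemma 5. For $w\in J_0$ near $z_0$ we have $g_n(w)\in J_{-n}$, so
$$\operatorname{dist}(\lambda_nv_n(w),\lambda_nI_n)\le K|\lambda_nv_n(w)|\,|v_n(w)|\to0.$$
Passing to a subsequence along which the lines converge, we see that $\Phi_x$ maps a neighbourhood of $z_0$ in $J_0$ into a line through $0$.

Now, for almost every pair, the germ $T=\Phi_x\circ\Phi_y^{-1}$ has $T(0)=0$ and $T'(0)=1$. It maps a subset $Z$ of a line into a line, and $|T'|=1$ on $Z$. The set $Z$ accumulates at $0$, because $\mu_0$ has no atoms. The two lines therefore coincide, and after a rotation we may take them to be $\mathbb R$. By the identity theorem $T$ is real on $\mathbb R$. So $T'=1$ on $Z$ near $0$, and $T=\mathrm{id}$. This contradicts nonlinearity and proves the claim.

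Take a pair as in the claim, a rational disc $O$ to which both orbits extend, and $w\in J_0\cap O$ with $|F(w)|\ne1$. By symmetry we may assume $|F(w)|>1$. By (8), there are rational discs $O_1\ni w$ and $O_2\ni z_0$ and rational numbers $\tau,\kappa$ such that (11) holds for large $n$, with sign $+$ for $x$ and sign $-$ for $y$.

There are countably many choices of these data and of the threshold for $n$. One choice serves a set of pairs of positive measure. Fubini's theorem and (4) finish the proof. ∎

By Lemma 3, choose $R\le1/4$ so that the orbits extending to $B(z_0,2R)$ have positive measure. Fix $r>0$ with
$$r\le R/10,\qquad 8C_0r/R\le\kappa.\tag{12}$$
Choose $p$ so that a positive measure of those orbits have $z_0\in B(p,r)$, and put
$$B=B(p,r),\qquad U=B(p,R).$$
These orbits extend to $U$. By (4) there are a continuous function $0\le\varphi\le1$ supported in $B$, a number $c>0$ and an event $A$ of positive probability such that
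$$\mu_0(\varphi)\ge c,\qquad q(\omega):=Q^U_\omega(H_\omega(U))>0\qquad(\omega\in A).\tag{13}$$

**Lemma 8.** *There are an integer $\ell$ with $e^{-\gamma\ell}\le r$ and an event $A_*\subset A\cap\theta^\ell A$ of positive probability, with return times at least $2\ell$, such that the following holds. For $\omega\in A_*$ there are measurably chosen branches $\beta^0_\omega,\beta^1_\omega:U\to B$ of $f_{-\ell,0}$ with*
$$|(\beta^1_\omega)'(p)|\ge e^{2\kappa}|(\beta^0_\omega)'(p)|.\tag{14}$$

*Proof.* Shrink $\Omega_1$ so that $\mu_0(\varphi_i)\ge c'>0$ on it, for fixed continuous functions $\varphi_i\ge0$ supported in $O_i$.

Let $\omega\in A$ be typical, and choose a large $n$ with $\theta^{-n}\omega\in\Omega_1$. Lemma 4 gives branches $b_i:U\to O_i$ of $f_{-n,0}$ for $i=1,2$. Next choose a large $n'$ with $\theta^{-n-n'}\omega\in A$. Lemma 4, applied to $E^\pm_{\theta^{-n}\omega}$, gives branches $g^\pm:O\to B$ of $f_{-n-n',-n}$ satisfying (11). The derivatives of the $b_i$ cancel in the following sum, so
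$$\log\frac{|(g^+\circ b_1)'(p)|}{|(g^+\circ b_2)'(p)|}+\log\frac{|(g^-\circ b_2)'(p)|}{|(g^-\circ b_1)'(p)|}>4\kappa.$$
Hence two of these four branches satisfy (14), with $\ell=n+n'$ as large as we like.

One such value of $\ell$ serves a set of $\omega$ of positive measure. Select the pair measurably from the finite set of branches, and apply (R). ∎

## 5. Unique factorization of branches

We want to replace occurrences of $\beta^0$ by $\beta^1$ inside long branches. To count the results, we need a notion of occurrence that is unaffected by replacements made elsewhere.

Fix $\omega\in A_*$. Call $s\le0$ a *switch time* if $\theta^s\omega\in A_*$. For such $s$ write $\beta^i_s=\beta^i_{\theta^s\omega}$, a branch of $f_{s-\ell,s}$. Let $\mathcal T$ consist of all $s$ and $s-\ell$ with $s$ a switch time. Distinct elements of $\mathcal T$ differ by at least $\ell$, and $s-\ell,s$ are consecutive elements. All times in this section belong to $\mathcal T$.

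For $a\le b$, let $\mathcal G_{a,b}$ be the set of branches $g$ of $f_{a,b}$ on $U$ such that
$$\operatorname{diam}f_{a,t}(g(U))\le2r\qquad(t\in\mathcal T,\ a\le t<b).$$
Thus $\mathcal G_{a,a}=\{\mathrm{id}\}$. For $a\le t\le b$ we have:

* **(G1)** If $g\in\mathcal G_{a,b}$, then $f_{a,t}\circ g\in\mathcal G_{t,b}$.
* **(G2)** If $g_1\in\mathcal G_{a,t}$, $g_2\in\mathcal G_{t,b}$, and $g_2(U)$ meets $B(p,3r)$, then $g_1\circ g_2\in\mathcal G_{a,b}$.

For (G2), note that either $g_2=\mathrm{id}$ or $g_2(U)\subset B(p,5r)\subset U$.

**Lemma 9.** *There are connected open sets $V_a$ with $B\subset V_a\subset B(p,3r)$ such that, for every $g\in\mathcal G_{a,b}$, the set $g(V_b)$ is either contained in $V_a$ or disjoint from it.*

*Proof.* Let $W_a$ be the union of the *pieces* $g(B)$, over $b\ge a$ and $g\in\mathcal G_{a,b}$. Let $V_a$ be the component of $W_a$ containing $B$. We prove $V_a\subset B(p,3r)$ by downward induction, starting from $V_0=B$.

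Let $Z$ be a component of the union of the pieces with $b>a$. Choose a piece $g(B)\subset Z$ with $b>a$ minimal. The set $f_{a,b}(Z)$ is connected and contains $B$, and by (G1) it lies in $W_b$. So it lies in $V_b\subset U$. Since $g(U)$ is a component of $f_{a,b}^{-1}(U)$, we get $Z\subset g(U)$, and hence $\operatorname{diam}Z\le2r$. As $V_a$ is the union of $B$ and those $Z$ that meet $B$, the induction is complete.

For $g\in\mathcal G_{a,b}$, apply (G2) to the pieces making up $V_b$. This shows that $g(V_b)$ is a connected subset of $W_a$, which gives the last assertion. ∎

Call $g\in\mathcal G_{a,b}$ a *word* if $g(V_b)\subset V_a$. By Lemma 9 it suffices that $g(V_b)$ meet $V_a$. By (G2), words with matching times compose to words.

A time $t\in[a,b]$ is a *cut* of $g$ if $g=g_1\circ g_2$ for words $g_1\in\mathcal G_{a,t}$ and $g_2\in\mathcal G_{t,b}$. These factors are determined by $g$ and $t$. A word with $a<b$ is *prime* if its only cuts are $a$ and $b$.

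**Lemma 10.** (a) *Every word with $a<b$ is a composition of primes in exactly one way. The break points are its cuts.*

(b) *Let $g\in\mathcal G_{a,b}$ be a word, let $z\in V_b$, and put $w=f_{a,t}(g(z))$. If $w\in V_t$ and some $g_1\in\mathcal G_{a,t}$ has $g_1(w)=g(z)$, then $t$ is a cut of $g$.*

*Proof.* (a) A factorization exists by induction on $b-a$, and its break points are cuts. Suppose that $t<t'$ are cuts, with $g=g_1\circ g_2=\tilde g_1\circ\tilde g_2$ respectively. The middle factor $k=f_{a,t}\circ\tilde g_1$ lies in $\mathcal G_{t,t'}$ by (G1). Since $k\circ\tilde g_2=g_2$, the set $k(V_{t'})$ meets $V_t$, so $k$ is a word.

A cut strictly between two consecutive break points would therefore split the corresponding prime into two words. So the break points are exactly the cuts, and the factorization is unique.

(b) By (G1) and Lemma 9, both $g_1$ and $g_2=f_{a,t}\circ g$ are words. The branches $g$ and $g_1\circ g_2$ agree at $z$, so they are equal. ∎

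Both $\beta_s^0$ and $\beta_s^1$ are prime words, because $s-\ell$ and $s$ are consecutive in $\mathcal T$. Let $N_i(g)$ be the number of prime factors of $g$ of the form $\beta^i_s$. By Lemma 10(a), a *switch* $\beta_s^0\to\beta_s^1$ gives a new word and leaves all other prime factors unchanged.

Moreover, for any word $g$ and any $z\in B$,
$$\text{each switch multiplies }|g'(z)|\text{ by at least }e^{\kappa}.\tag{15}$$
To see this, write $g=g_1\circ\beta_s^0\circ g_2$ and $w=g_2(z)\in B(p,3r)$. By (1) and (14),
$$\log|(\beta_s^1)'(w)|-\log|(\beta_s^0)'(w)|\ge2\kappa-6C_0r/R.$$
Both points $\beta^i_s(w)$ lie in $B$, so the values of $\log|g_1'|$ at them differ by at most $2C_0r/R$. Now (15) follows from (12).

## 6. Counting, and the proof of Theorem A

**Proposition 11.** *There are constants $h',\chi'>0$ with $h'/\chi'>\alpha$ such that the following holds. For almost every $\omega\in A_*$ and all large $n$ with $\theta^{-n}\omega\in A_*$, at least $e^{h'n}$ branches $g$ of $f_{-n,0}$ on $U$ satisfy*
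$$g(U)\subset B(p,5r),\qquad |g'|\ge e^{-\chi'n}\ \text{ on }B(p,5r).$$

*Proof.* Let $Y$ be the set of orbits $x$ such that $\omega\in A_*$, $z_0\in B$, $z_{-\ell}=\beta^0_\omega(z_0)$, and $S^{-\ell}x$ extends to $U$. By (13),
$$2\delta:=m(Y)=\int_{A_*}\frac{\mu_0(B)\,q(\theta^{-\ell}\omega)}{D_{-\ell,0}}\,d\mathbb P>0.$$
Choose $\eta\in(0,1)$ so small that
$$\frac{1+2\eta}{1-\eta}\le e^{\alpha\kappa/2},\qquad \vartheta:=\kappa\eta\delta<\chi.$$
Put
$$h'=h-\alpha\vartheta/2-\varepsilon,\qquad\chi'=\chi-\vartheta+2\varepsilon.$$
Since $h=\alpha\chi$, we can fix $\varepsilon>0$ so small that $h'>\alpha\chi'$.

**Step 1: typical words.** Fix a typical $(\omega,z)$ with $\omega\in A_*$ and $z\in B$. Let $n\to\infty$ with $\theta^{-n}\omega\in A_*$, and write $q=q(\omega)$ and $D=D_{-n,0}$.

By (3) and (13), the pasts of $z$ that extend to $U$ and have $z_{-n}\in B$ carry $Q_{\omega,z}$-measure at least $qc-o(1)$. By Birkhoff's theorem, after discarding a set of measure $o(1)$ they also satisfy
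$$|g_n'(z)|\ge e^{-(\chi+\varepsilon)n},\qquad\#\{s\in[-n+\ell,0]:S^sx\in Y\}\ge\delta n.\tag{16}$$
Each branch has probability $1/D$, so for large $n$ we obtain at least $qcD/2$ distinct branches $g=g_n$.

Each of them lies in $\mathcal G_{-n,0}$, because the gaps of $\mathcal T$ are at least $\ell$ and $e^{-\gamma\ell}\le r$. Each is a word, because $g(z)\in B$.

Suppose that $s$ is counted in (16). Then $s$ is a switch time and $z_s,z_{s-\ell}\in B$. The past at time $s-\ell$ extends to $U$, so it supplies $g_1\in\mathcal G_{-n,s-\ell}$ with $g_1(z_{s-\ell})=z_{-n}$. By (G2), $g_1\circ\beta^0_s\in\mathcal G_{-n,s}$. Lemma 10(b) shows that $s-\ell$ and $s$ are cuts of $g$, and the factor between them is $\beta_s^0$. Therefore $N_0(g)\ge\delta n$.

**Step 2: balance.** Switches and their inverses partition the words in $\mathcal G_{-n,0}$ into cubes $\{0,1\}^N$, where $N=N_0+N_1$. In a cube with $N\ge\delta n$, Chebyshev's inequality shows that the proportion of words with $N_1>(1+\eta)N_0$ is $O(1/n)$. There are at most $D$ words in all. So for large $n$ there is a set $\mathcal W$ of at least $qcD/4$ words with
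$$|g'(z)|\ge e^{-(\chi+\varepsilon)n},\qquad N_0\ge\delta n,\qquad N_1\le(1+\eta)N_0.$$

**Step 3: switching.** Put $k=\lfloor\eta\delta n\rfloor$, so that $k\le\eta N_0$ on $\mathcal W$. Each $g\in\mathcal W$ has $\binom{N_0}k$ *descendants*, obtained by making $k$ switches. Distribute a unit mass from $g$ equally among them.

A descendant has at most $\binom{N_1+k}k$ parents, all with the same values of $N_0$ and $N_1$. So it receives mass at most
$$\binom{N_1+k}{k}\Big/\binom{N_0}{k}\le\left(\frac{N_1+k}{N_0-k}\right)^k\le\left(\frac{1+2\eta}{1-\eta}\right)^k\le e^{\alpha\kappa k/2}.$$
The number of distinct descendants is therefore at least $\frac14qcD\,e^{-\alpha\kappa k/2}$. Since $D=e^{hn+o(n)}$, this exceeds $e^{h'n}$ for large $n$.

By (15), each descendant has $|g'(z)|\ge e^{-(\chi+\varepsilon)n+\kappa k}$. By (1), it has $|g'|\ge e^{-\chi'n}$ on $B(p,5r)$ for large $n$. Being a word, it maps $U$ into $B(p,5r)$. ∎

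**Proof of Theorem A.** Lemma 3 gives the assertions about $\chi$ and $\dim\mu_0$. An exceptional sequence has $\dim J_0=\dim\mu_0\in\{1,2\}$, so the two alternatives exclude each other. If the system is linear, Proposition 6 gives the second alternative.

Suppose that it is not linear. Choose $n_0$ and a subset of $A_*$ of positive measure on which Proposition 11 holds for all $n\ge n_0$. By (R) we may assume that its return times are at least $n_0$. For typical $\omega$, let $0\le t_0<t_1<\cdots$ be the visit times to this subset. Let $\mathcal F_j$ be the family of branches of $f_{t_{j-1},t_j}$ given by Proposition 11.

Consider the *cylinders* $g_1\circ\dots\circ g_j(U)$ with $g_i\in\mathcal F_i$. Distinct cylinders of the same level are disjoint. Every map sends $U$ into $B(p,5r)\Subset U$, so by the Schwarz lemma each infinite sequence $(g_i)$ determines one limit point. Every cylinder meets $J_{t_0}$, because $U$ meets $J_{t_j}$. So all limit points lie in $J_{t_0}$.

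Let $\nu$ be the law of the limit point when the $g_i$ are chosen independently and uniformly. A cylinder of level $j$ has mass at most $e^{-h'(t_j-t_0)}$.

A limit point $y$ has the form $G(y')$, where $G=g_1\circ\dots\circ g_j$ and $y'\in B(p,5r)$. By the chain rule, $|G'(y')|\ge e^{-\chi'(t_j-t_0)}$. By (1), applied on $B(y',R/2)$, the cylinder $G(U)$ contains $B(y,\rho_j)$, where $\rho_j=Re^{-\chi'(t_j-t_0)}/(4C_0)$. Thus
$$\nu(B(y,\rho_j))\le e^{-h'(t_j-t_0)}.$$
Since $t_{j+1}/t_j\to1$, the lower local dimension of $\nu$ is at least $h'/\chi'$ at every limit point. The mass distribution principle gives $\dim J_{t_0}\ge h'/\chi'$.

Finally, $J_{t_0}$ is a Lipschitz image of $J_0$. So the first alternative holds with $\alpha'=h'/\chi'$. ∎

## 7. Polynomials

**Proof of Theorem B.** Put $\psi(z)=\frac12\log(1+|z|^2)$. The function $\psi\circ f_n/d_n-\psi$ differs from $u_n$ by a constant. It is nonnegative at $0$ and nonpositive at a zero of $f_n$. So by (2) its modulus is at most $\frac12+\log L_n$.

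Hence $G_n=\lim_b\psi\circ f_{n,b}/D_{n,b}$ exists uniformly on $\mathbb C$. It is continuous and nonnegative, $G_n-\psi$ is bounded, and
$$dd^cG_n=\mu_n\ \text{ on }\mathbb C,\qquad G_{n+1}\circ f_n=d_nG_n.$$

Where $G_n>0$, orbits tend to infinity and $G_n$ is harmonic. The compact sets $K_n=\{G_n=0\}$ are uniformly bounded along a subsequence, by recurrence. So orbits in them do not tend to infinity. Thus $G_n$ is the Green function of the escaping set $\mathbb C\setminus K_n$, the measure $\mu_n$ is harmonic measure, and $J_n=\partial K_n$.

Case (L) is impossible, since $J_0\ne\hat{\mathbb C}$. In cases (P) and (C), the point $M_n(\infty)$ is totally ramified for $z^D$ or $T_D$, with $D$ arbitrarily large. In case (C) this forces $M_n(\infty)=\infty$. In case (P) it does so after replacing all $M_n$ by $1/M_n$ if necessary. So the $M_n$ are affine, and $J_0$ is a circle or a segment. Theorem A now gives the first assertion.

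Next we derive the random form of a formula of Przytycki [Pr]; compare [LZ]. Let $a$ be the leading coefficient of $f_0$. Then
$$\int\log|z-w|\,d\mu_0(z)=G_0(w)+\log\operatorname{cap}K_0,\qquad\operatorname{cap}K_1=|a|(\operatorname{cap}K_0)^{d_0}.$$
Factor the Euclidean derivative of $f_0$, and convert to the spherical metric. With $v_n=\log\operatorname{cap}K_n-2\mu_n(\psi)$, this gives
$$\int\log|f_0'|\,d\mu_0=\log d_0+\sum_wG_0(w)+v_1-v_0,$$
where $w$ runs over the finite critical points of $f_0$, with multiplicity. Take Birkhoff averages along a subsequence on which $v_n$ is bounded. We obtain
$$\chi=h+\mathbb E\sum_wG_0(w).\tag{17}$$

If $J_0$ is connected then so is $J_1$, so connectedness has probability $0$ or $1$. When $J_0$ is connected, $G_0$ has no critical point outside $K_0$. Since $G_0=G_1\circ f_0/d_0$, all finite critical points of $f_0$ then lie in $K_0$. So $\alpha=1$ by (17), and Theorem A completes the proof. ∎

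**Proof of Theorem C.** In both parts (H) holds, because $L_n\le d(1+|c_n|)^2$.

(b) An affine conjugacy to $z^2$ or to $T_2=2z^2-1$ fixes the critical point $0$, so $M_n(z)=z/a_n$. Case (P) gives $c_n=0$. Case (C) gives $a_{n+1}=a_n^2/2$ and $c_n=-a_{n+1}$. In both cases $c_{n+1}=-c_n^2/2$.

Conversely, this relation and recurrence force $c_n\equiv0$ or $|c_n|\equiv2$. In the first case $J_0$ is a circle. In the second, taking $a_n=-c_{n-1}$ shows that $J_0$ is a segment. If the $c_n$ are independent, the relation forces them to be constant, hence equal to $0$ or $-2$.

(a) From now on we use the Euclidean metric. Put $s=d^{-1/(d-1)}$ and $\Delta=\{|z|\le s\}$. Since $s^d+\delta_d=s$, every $f_n$ maps $\Delta$ into itself, so $\Delta\subset K_n$. By (17), $\alpha=1$. Case (P) would force $c_n=0$, and case (C) is impossible because $K_0$ has interior. Hence $\dim J_0>1$.

For the upper bound we use the mean porosity theorem of [KR], in the form used in [PR]:

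> Let $E\subset\mathbb C$ be compact. Suppose there is $C$ such that every $z\in E$ admits an increasing sequence of positive integers $k_j\le Cj$ for which the disc of radius $2^{-k_j}$ about $z$ contains a disc of radius $2^{-k_j}/C$ disjoint from $E$. Then $\dim E<2$.

Put $\zeta_n=c_n/\delta_d$. By the equality case of the triangle inequality, $f_{n,n+2}(\Delta)$ meets $\partial\Delta$ only if $|\zeta_n|=1$ and $\zeta_{n+1}=\zeta_n^d$.

Suppose first that it meets $\partial\Delta$ almost surely. Then $f_n(\zeta_{n-1}z)=\zeta_n(z^d+\delta_d)$. So $J_0$ is a rotated copy of the Julia set of the parabolic polynomial $z^d+\delta_d$. The Julia set of a geometrically finite polynomial has dimension less than two [Mc].

Otherwise, since $J_n$ is compact and nowhere dense, there are $0<t\le s^d$ and $t'>0$ such that a time $n$ is *good* with positive probability, in the following sense:

* $f_{n-2,n}(\Delta)\subset\{|z|\le s-t\}$;
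* every disc of radius $t/2$ centred on $J_n$ contains a disc of radius $t'$ disjoint from $J_n$.

Let $z\in J_0$, and put $z_n=f_{0,n}(z)$ and $\rho_n=|f_{0,n}'(z)|^{-1}$. We have $s\le|z_n|\le2$, so $1\le|f_n'(z_n)|\le d2^{d-1}$.

At a good time $n\ge2$, all finite critical values of $f_{0,n}$ have modulus at most $s-t$. So the disc of radius $t$ about $z_n$ pulls back univalently to $z$. By Koebe's theorem, the disc of radius $C\rho_n$ about $z$ contains a disc of radius $\rho_n/C$ disjoint from $J_0$, with $C$ independent of $z$ and $n$.

At a good time, $z_{n-2}$ is also at a definite distance from $\Delta$. Hence $|f_{n-2}'(z_{n-2})|\ge1+t''$ for a fixed $t''>0$. If $n_j$ denotes the $j$-th good time, then for a large fixed $N$ the radii $\rho_{n_{Nj}}$ decrease by a factor of at least $4$ at each step.

Finally, $n_j\le C(\omega)j$ by Birkhoff's theorem, and $\rho_n\ge(d2^{d-1})^{-n}$. So the integers $k_j=\lfloor-\log_2(C\rho_{n_{Nj}})\rfloor$ satisfy the mean porosity condition, uniformly in $z$. Hence $\dim J_0<2$. ∎
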